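\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newenvironment{pf}{\par\noindent{\bf Proof.}}{\hfill$\diamondsuit$\par\medskip}

\begin{document}

\title[A uniform gap for the first conformal eigenvalue]{On a uniform gap for the first conformal eigenvalue of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the first conformal eigenvalue of a closed manifold of dimension $n\ge2$ exceeds that of the round sphere by a constant depending only on $n$, unless the manifold is diffeomorphic to the sphere or to a connected sum of sphere bundles over the circle. On these manifolds there is no gap. This gives a differentiable sphere theorem and disproves, for every $n\geq3$, the conjecture of Karpukhin and Medvedev that the Friedlander--Nadirashvili invariant is a cobordism invariant.
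\end{abstract}

\maketitle

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and write $\lambda_1$ for the lowest positive eigenvalue of $\Delta=-\mathrm{div}\,\nabla$. The first conformal eigenvalue of $(M,g)$ and the Friedlander--Nadirashvili invariant of $M$ are
$$\Lambda_1(M,[g])=\sup_{\tilde g\in[g]}\lambda_1(\tilde g)\,Vol_{\tilde g}(M)^{\frac2n},\qquad I_1(M)=\inf_g\Lambda_1(M,[g]).$$
We ask by how much $\Lambda_1(M,[g])$ must exceed its value on the round sphere.

That value is $n\omega_n^{2/n}$, where $\omega_n$ is the volume of $\Sp^n$ \cite{Her,EI}. Friedlander and Nadirashvili \cite{FN} and Colbois and El Soufi \cite{CE} showed that
\begin{equation}\label{low}\Lambda_1(M,[g])\ge n\omega_n^{\frac2n}.\end{equation}
Petrides \cite{P15,P14} proved that the inequality is strict unless $(M,g)$ is conformally the round sphere. This is what ensures the existence of maximal metrics \cite{P14,P22,Vin}, but it gives no lower bound on the difference. Jammes \cite{Jam} bounded $I_1$ from above in each dimension. For surfaces, the works of Girouard \cite{Gir}, Petrides \cite{P14} and Karpukhin and Medvedev \cite{KM} show that $I_1(M)=8\pi$ exactly when the Euler characteristic is even; in the odd case the excess comes from a compactness argument and depends on the genus. Karpukhin and Medvedev conjectured that $I_1$ is a cobordism invariant in all dimensions. For $n\ge3$, we know of no manifold for which $I_1(M)>n\omega_n^{2/n}$ had been established.

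Let $\mathcal S_n$ be the class of manifolds diffeomorphic to $\Sp^n$ or to a finite connected sum of copies of $\Sp^1\times\Sp^{n-1}$ and of the mapping torus of a reflection of $\Sp^{n-1}$. We determine exactly when the strict inequality can be replaced by a gap:

\begin{theo}\label{main}
For every $n\ge2$ there is $\eps_n>0$ such that the following holds for all closed connected manifolds $M$ of dimension $n$.
\begin{enumerate}
\item[(i)] If $M\notin\mathcal S_n$, then $\Lambda_1(M,[g])\ge(1+\eps_n)\,n\omega_n^{\frac2n}$ for every metric $g$.
\item[(ii)] If $M\in\mathcal S_n$, then $I_1(M)=n\omega_n^{\frac2n}$.
\end{enumerate}
\end{theo}

Thus a manifold with finite fundamental group and $\Lambda_1(M,[g])<(1+\eps_n)n\omega_n^{2/n}$ is diffeomorphic to the standard sphere, with no assumption on curvature. For $n\ge3$ the torus $\mathbb T^n$ is null-cobordant and is not in $\mathcal S_n$, since its fundamental group is not free. The conjecture of \cite{KM} therefore fails in all these dimensions. For $n=2$ we obtain a gap independent of the genus. Since $\Lambda_1\le nV_c^{2/n}$ \cite{LY,EI}, the conformal volume $V_c$ also has a uniform gap outside $\mathcal S_n$. We do not find the best constant $\eps_n$; another conjecture in \cite{KM} predicts that it is $\frac12$ when $n=2$.

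\medskip The proof of (i) starts from the assumption that $\Lambda_1$ is nearly minimal. We first obtain balanced maps into large spheres with nearly minimal $n$-energy (Lemma \ref{bal}). This is an analogue of the min-max characterization of Karpukhin and Stern for surfaces \cite{KS}. These maps allow us to improve any almost conformal map $M\to\Sp^n$ of odd degree (Lemmas \ref{poin}--\ref{dich}), through a stability form of Hersch's argument; compare \cite{KNPS}. Modulo rotations, the almost conformal maps then form a negatively curved manifold bounded by $M$ (Lemma \ref{fill}). Here we use the Poisson kernel embedding of Besson, Courtois and Gallot \cite{BCG} and a gluing in the spirit of \cite{FIK}. Fillings of another kind, by minimal varieties, were used to study the conformal volume in \cite{Gro,BK}. Finally, this manifold is a handlebody unless it contains an expanding set (Lemma \ref{geo}). We exclude such a set by a recursion modelled on the relation between balanced separators and tree-width \cite{RS}.

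\medskip Constants $C,c>0$ depend only on $n$ and on their subscripts. We write $\sigma$ for the uniform probability measure on $\Sp^n$, $\|\mu\|$ for the total variation of a measure, and $|df|$ for the Hilbert--Schmidt norm. The quantities $\|df\|_n=\|df\|_{L^n(M)}$ and
$$e(f)=\omega_n^{-1}\big(|df|^2/n\big)^{\frac n2}dv_g,\qquad E(f)=e(f)(M),\qquad L=\Big(\Lambda_1(M,[g])\big/n\omega_n^{\frac2n}\Big)^{\frac n2}$$
are conformally invariant, and $E(\mathrm{id}_{\Sp^n})=1$. The eigenvalue bound enters the proof of (i) only through the following lemma.

\begin{lem}\label{bal}
Let $\beta$ be a probability measure on $M$ with bounded density, and let $\eta>0$. There are $N\ge n$ and a smooth map $\Psi:M\to\Sp^N$ with $E(\Psi)\le L+\eta$ and $|\int\Psi\,d\beta|\le\eta$.
\end{lem}

\begin{pf}
Fix $\Lambda>\Lambda_1(M,[g])$. For a probability density $b$ and a vector-valued map $\Psi$, put
$$B(b,\Psi)=\int_M\big(|d\Psi|^2b^{1-\frac2n}-\Lambda|\Psi|^2b\big)dv_g,$$
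with $b^0=1$. This is concave in $b$. If $b$ is smooth and positive, a first eigenfunction $f$ of $b^{2/n}g$ satisfies $\max_{a\in\R}B(b,f-a)<0$, which is an open condition on $b$.

Let $(b_j)$ be uniformly dense among the smooth positive probability densities, and let $S_k$ be the convex hull of $b_1,\dots,b_k$. Finitely many eigenfunctions $f_i$ and a partition of unity $(\chi_i)$ on $S_k$ give maps $\Psi_b=(\sqrt{\chi_i(b)}f_i)_i$, continuous in $b\in S_k$, with $B(b,\Psi_b-a)<0$ for every vector $a$. This property survives dilations and translations. We dilate $\Psi_b$ so that its variance for $dv_g$ is $1$. We then translate it so that the strictly convex function $a\mapsto\int(|\Psi_b-a|^2+k^{-2})^{1/2}d\beta$ is minimal at $0$. Both operations are continuous in $b$, and
\begin{equation}\label{med}\int\Psi_b\,(|\Psi_b|^2+k^{-2})^{-\frac12}\,d\beta=0.\end{equation}
Comparing with $a$ equal to the mean of $\Psi_b$ bounds $\|\Psi_b\|_{L^2}$ independently of $b$ and $k$.

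Ky Fan's inequality \cite{Fan} says that if $\Phi(b,b')$ is continuous in $b$ and concave in $b'$ on a compact convex set, and $\Phi(b,b)\le0$ for all $b$, then $\Phi(b,\cdot)\le0$ for some $b$. It gives a map $\Psi_k$ among the $\Psi_b$ with $B(b',\Psi_k)\le0$ for all $b'\in S_k$. Taking $b'=b_1$, we see that $(\Psi_k)$ is bounded in $W^{1,2}(M,\ell^2)$. As in \cite{Vin}, this gives compactness modulo isometries. Indeed, we may rotate $\Psi_k$ so that its $j$-th coefficient in an eigenbasis of $\Delta_g$ lies in $\R^j\subset\ell^2$ for each $j$. A subsequence then converges weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere to a nonconstant map $\Psi$. We have $B(b,\Psi)\le0$ for all $b=b_j$, hence for every bounded probability density $b$.

Let $h=|d\Psi|/|\Psi|$, with $h=0$ where $\Psi=0$, and let $h_T=\min(h,T)$. The choice $b=h_T^n/\|h_T\|_n^n$ gives $\|h_T\|_n^2\le\Lambda$, so that $\|h\|_n^2\le\Lambda$. The Poincar\'e inequality for $\log(|\Psi|^2+s)$, with $s\to0$, shows that $\Psi\ne0$ almost everywhere. The map $\Phi=\Psi/|\Psi|$ is thus in $W^{1,n}$ with $\|d\Phi\|_n^2\le\Lambda$, and $\int\Phi\,d\beta=0$ by (\ref{med}).

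Finally we smooth $\Phi$ as in \cite{SU}. Its mollifications $\Phi^s$ converge to it in $W^{1,n}$, and the Poincar\'e inequality gives, for small $s$,
\begin{equation}\label{moll}1-|\Phi^s(p)|\le C\|d\Phi\|_{L^n(B_s(p))}.\end{equation}
So $|\Phi^s|\to1$ uniformly. We keep finitely many coordinates of $\Phi^s$ and normalize. This proves the lemma, since $\Lambda$ is arbitrarily close to $\Lambda_1(M,[g])$.
\end{pf}

We call \emph{$\delta$-chart} a smooth map $u:M\to\Sp^n$ of nonzero degree modulo $2$ with $E(u)\le1+\delta$, where $\delta>0$ is small. It need not be injective. We set
$$\nu_u=\frac{|\det du|}{\omega_n\,\#u^{-1}(u(\cdot))}\,dv_g=\theta_u^2\,dv_g,\qquad\theta_u\ge0.$$
The area formula gives $u_*\nu_u=\sigma$. Also $\nu_u\le e(u)$, so $\|e(u)-\nu_u\|\le\delta$. If $\gamma$ is a M\"obius transformation with conformal factor $|\gamma'|$, then $\nu_{\gamma u}=(|\gamma'|^n\circ u)\,\nu_u$, and $\gamma u$ is a $\|\gamma'\|_\infty^n\delta$-chart.

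In the next three lemmas, gradients are measured in the metric $(|du|_g^2/n+s)g$. We denote by $m$ its volume measure divided by $\omega_n$, and take $s>0$ so small that $m(M)\le1+2\delta$. Thus $m\ge\nu_u$ and $\|m-\nu_u\|\le2\delta$. We write $\|\cdot\|_2$ for the norm of $L^2(m)$. The singular values $s_i$ of $du$ and their product $J$ satisfy $\sum s_i^2\le n$ and $Jm\geq\nu_u$. By the arithmetic-geometric mean inequality,
\begin{equation}\label{sing}\sum(s_i-1)^2\le2n(1-J),\quad 0\le n-|du|^2\le n(1-J),\quad\int(1-J)\,dm\le2\delta.\end{equation}
Fix a small $\kappa=\kappa(n)>0$. Let $G$ be the open set of points $x$ at which $u^{-1}(u(x))=\{x\}$ and $\max|s_i-1|<\kappa$. Where the first condition fails we have $\nu_u\le m/2$. Hence $m(M\setminus G)\le C\delta$. We set
$$Q(f,f')=\int\big(\langle df,df'\rangle-n\langle f,f'\rangle\big)dm,\qquad Q(f)=Q(f,f).$$

\begin{lem}\label{poin}
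Let $u$ be a $\delta$-chart and let $w:M\to\R^N$ be smooth.
\begin{enumerate}
\item[(a)] If $f:M\to[0,1]$ is Lipschitz, $\hat f=\int f\,d\nu_u$ and $Y\subset M$ is measurable, then
$$\int|f-\hat f|\,d\nu_u\le C\Big(\|df\|_{L^n(Y)}+(\nu_u(M\setminus Y)+\delta)^{1-\frac1n}\|df\|_n+\delta\Big).$$
\item[(b)] If $A:\R^{n+1}\to\R^N$ is linear, then $|Q(Au,w)|\le C|A|(\sqrt\delta\,\|dw\|_2+\delta\|w\|_\infty)$.
\item[(c)] If $G'\subset G$, $|w|\le K$ and $m(M\setminus G')+|\int w\,dm|+|\int w\otimes u\,dm|\le K\delta$, then
$$\int_{G'}\big((2n+1)|w|^2-|dw|^2\big)dm\le C_K\Big(\sqrt\delta\,\|dw\|_2\|w\|_2^{\frac2{n+1}}+\delta^2\Big).$$
\end{enumerate}
\end{lem}

\begin{pf}
Let $f$ be a smooth function and $t$ a regular value of $f$. On regular values $y$ of $u$, the parity of $\#(u^{-1}(y)\cap\{f\ge t\})$ is locally constant outside $u(\{f=t\})$. It therefore defines the indicator $\chi_t$ of a set of finite perimeter, whose perimeter measure is at most the area measure of $u(\{f=t\})$ \cite[4.5.6, 4.5.11]{Fed}. Put $F=\min f+\int_{\min f}^{\max f}\chi_t\,dt$. Then $F(y)$ is the alternating sum of the values of $f$ on $u^{-1}(y)$, listed in decreasing order. There is an odd number of them, so $F(y)$ lies between the least and the greatest. In particular $F\circ u=f$ on $G$. The coarea formula gives $|DF|\le Cu_*(|df|\,m)$.

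If $0\le f\le1$, the Poincar\'e inequality in $BV(\Sp^n)$ now gives $\int|f-\hat f|\,d\nu_u\le C\int|df|\,dm+C\delta$. H\"older's inequality and an approximation prove (a).

Apply the construction to each component of $w$. The resulting map $F$ satisfies $|F(y)|\le\sum_{u(x)=y}|w(x)|$. Let $\phi\in C^1(\Sp^n,\R^N)$ have bounded Laplacian. In the identity $\int\langle F,\Delta\phi\rangle=\int\langle DF,d\phi\rangle$ we separate $u(G')$ from its complement, and get
\begin{multline}\label{ibp}
\Big|\int_{G'}\big(\langle w,(\Delta\phi)\circ u\rangle-\langle dw\circ du^{-1},(d\phi)\circ u\rangle\big)J\,dm\Big|\\
\le\int_{M\setminus G'}\big(C\|d\phi\|_\infty|dw|+|w|\,|(\Delta\phi)\circ u|\big)dm.
\end{multline}
With $G'=G$ and $\phi(y)=Ay$, this and (\ref{sing}) give (b).

For (c), let $H$ equal $w\circ u^{-1}$ on $u(G')$ and $0$ elsewhere. Its projection $H_0$ on the spherical harmonics of degree at most $1$ satisfies $|H_0|\le C_K\delta$. Take $\phi=\Delta^{-1}(H-H_0)$. The next eigenvalue of $\Sp^n$ is $2n+2$, so $\|d\phi\|_{L^2}\le(2n+2)^{-1/2}\|H\|_{L^2}$. The gradient of Green's function is in $L^{(n+1)/n}$, so $\|d\phi\|_\infty\le C\|H\|_{L^{n+1}}\le C_K\|w\|_2^{2/(n+1)}$. Now (\ref{ibp}) gives
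$$\|H\|_{L^2}^2\le\frac{1+C\kappa}{\sqrt{2n+2}}\|H\|_{L^2}\|dw\|_{L^2(G',m)}+C_K\Big(\sqrt\delta\,\|dw\|_2\|w\|_2^{\frac2{n+1}}+\delta^2\Big).$$
Since $\|H\|_{L^2}^2=\int_{G'}|w|^2J\,dm$ and $\kappa$ is small, (c) follows from Young's inequality.
\end{pf}

We deduce that a balanced map of almost minimal energy is close to $u$. We shall use the pointwise inequality
\begin{equation}\label{conv}|b|^n\ge|a|^n+n|a|^{n-2}\langle a,b-a\rangle+c|b-a|^n.\end{equation}

\begin{lem}\label{comp}
Let $u$ be a $\delta$-chart. Let $\Psi:M\to\Sp^N\supset\Sp^n$ be smooth, with $E(\Psi)\le1+\delta$ and $|\int\Psi\,d\nu_u|\le\delta$. After composition with an isometry, $\Psi=(v,w)\in\R^{n+1}\times\R^{N-n}$ satisfies
$$\int\big(|\Psi-u|^2+|d(\Psi-u)|^2+|d(\Psi-u)|^n\big)dm+\Big|\int w\,dm\Big|+\Big|\int w\otimes u\,dm\Big|\le C\delta.$$
In particular $\|e(\Psi)-\nu_u\|\le C\sqrt\delta$, and $e(\Psi)(Y)\le C(m(Y)+\delta)$ for every measurable $Y$.
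\end{lem}

\begin{pf}
Let $A=(n+1)\int\Psi\otimes u\,dm$ and $z=\Psi-Au$. Then $A$ and $z$ are bounded, and $\int z\,dm$ and $\int z\otimes u\,dm$ are $O(\delta)$. Lemma \ref{poin}(c) with $G'=G$ gives
$$\|z\|_2^2\le\tfrac1{2n+1}\|dz\|_2^2+C\rho,\qquad\hbox{where }\rho=\sqrt\delta\,\|dz\|_2+\delta.$$
So $Q(z)\ge\frac12\|dz\|_2^2-C\rho$. By Lemma \ref{poin}(b), $|Q(Au,z)|\le C\rho$. The matrix $(Q(u_i,u_j))$ is $O(\sqrt\delta)$ by the same estimate, and its trace is $O(\delta)$ by (\ref{sing}). Hence $|Q(Au)|\le C\sqrt\delta\,|A^TA-I|+C\delta$. Since $|\Psi|=1$ and $u_*m\ge\sigma$,
$$|A^TA-I|\le C\big\||Au|^2-1\big\|_2\le C\|z\|_2\le C(\|dz\|_2+\sqrt\delta).$$
Altogether $Q(\Psi)\ge\frac12\|dz\|_2^2-C\rho$. But $Q(\Psi)\le C\delta$ by H\"older's inequality. Therefore $\|dz\|_2$, $\|z\|_2$ and $|A^TA-I|$ are $O(\sqrt\delta)$.

We rotate $\Psi$ so that the isometry $A(A^TA)^{-1/2}$ is the standard inclusion. Then $w$ is a component of $z$, and only the $L^n$ bound remains. Apply (\ref{conv}) with $a=du$ and $b=d\Psi$. By (\ref{sing}), replacing $|du|^{n-2}$ with $n^{(n-2)/2}$ changes the integral of the linear term by $O(\delta)$. Moreover
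$$\int\langle du,d(\Psi-u)\rangle dm=Q(u,\Psi-u)-\tfrac n2\|\Psi-u\|_2^2=O(\delta).$$
Since $E(\Psi)-E(u)\le\delta$, the bound follows.
\end{pf}

The next lemma is the main analytic step. It says that when $L$ is close to $1$, the excess energy of a chart can be removed without moving the chart much.

\begin{lem}\label{impr}
There are $\delta_0,C_1>0$, depending only on $n$, with the following property. If $L<1+\eps$ and $u$ is a $\delta$-chart with $C_1\eps\le\delta\le\delta_0$, then there is a $C_1\eps$-chart $u'$ with $\|\nu_{u'}-\nu_u\|\le C\delta^{1/4}$.
\end{lem}

\begin{pf}
It suffices to find, when $\eps\le\delta\le\delta_0$, a $(\frac\delta2+C\eps)$-chart $u'$ satisfying the same estimate. Indeed, with $C_1=4C$ we can then iterate, multiplying $\delta$ by $\frac34$ each time and summing a geometric series.

Lemma \ref{bal} with $\beta=\nu_u$ gives a map $\Psi=(v,w)$ as in Lemma \ref{comp}, with $E(\Psi)\le1+\eps$. Fix a small $t>0$. The set $\{|w|>t\}$ has measure at most $C_t\delta$, both for $m$ and for $e(\Psi)$. By the coarea formula there is a regular value $s\in(t,2t)$ of $|w|$ such that the image of $\{|w|=s\}$ under $v/|v|$ has area at most $C_t\delta$. Let $Z=\{|w|>s\}$.

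We project $v$ on $\Sp^n$ by the averaging method of \cite{HL}. Let $0\le\chi\le1$ be a smooth function on $\R^{n+1}$, equal to $1$ for $|y|\le\frac14$ and to $0$ for $|y|\ge\frac12$. For $|a|<\frac18$ put $\Pi_a(y)=(y-\chi(y)a)/|y-\chi(y)a|$. On the closed unit ball, $|d\Pi_a(y)|\le C/|y-a|$. So the mean over $a$ of $e(\Pi_av)(Z)$ is at most $Ce(\Psi)(Z)$. The linear homotopy from $u$ to $v$ sweeps out a set of volume at most $C\int|v-u|(|du|+|dv|)^ndm\le C\sqrt\delta$. We can thus choose $a$ outside this set so that $u'=\Pi_av$ satisfies
\begin{equation}\label{far}e(u')(Z)\le Ce(\Psi)(Z),\end{equation}
with $C$ independent of $t$. The map $u'$ is smooth and homotopic to $u$, and it equals $v/|v|$ outside $Z$.

Consider the set of points of $\Sp^n$ with an even number of preimages under $u'$ in $M\setminus Z$. Its perimeter is at most $C_t\delta$. Up to a null set it lies in $u'(Z)$, so its measure is at most $C_t\delta$. The isoperimetric inequality improves this to $C_t\delta^{n/(n-1)}$. Hence
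\begin{equation}\label{cover}e(u')(M\setminus Z)\ge1-C_t\delta^{\frac n{n-1}}.\end{equation}

Outside $Z$ we have $(1-|w|^2)|du'|^2\le|d\Psi|^2-|dw|^2$. Let $G_1$ be the part of $G$ where $|d(\Psi-u)|\le\kappa$, so that $e(\Psi)(M\setminus G_1)\le C\delta$. On $G'=G_1\setminus Z$ we have $|d\Psi|^2=n+O(\kappa)$ and $|dw|\le\kappa$. For small $\kappa$ and $t$, the mean value theorem gives
$$e(u')\le e(\Psi)+\tfrac13\big(2n|w|^2-|dw|^2\big)m\quad\hbox{on }G'.$$
On the rest of $M\setminus Z$ we use $e(u')\le(1+Ct^2)e(\Psi)$. Lemma \ref{poin}(c), with $K=C_t$, then yields
$$e(u')(M\setminus Z)\le e(\Psi)(M\setminus Z)+r,\qquad r=Ct^2\delta+C_t\delta^{1+\frac1{n+1}}.$$
With (\ref{cover}) and $E(\Psi)\le1+\eps$, this implies $e(\Psi)(Z)\le\eps+Cr$. By (\ref{far}), $E(u')\le1+C\eps+Cr$. We choose $t$, and then $\delta_0$, so that $Cr\le\delta/2$.

Finally $|u'-u|\le C|v-u|$, so $|\int u'\,d\nu_u|\le C\sqrt\delta$. Lemma \ref{comp}, with $C\sqrt\delta$ in place of $\delta$, gives $\|\nu_{u'}-\nu_u\|\le C\delta^{1/4}$.
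\end{pf}

Two charts either live on almost disjoint sets or almost differ by a M\"obius transformation:

\begin{lem}\label{dich}
Let $\eta>0$ and let $u,u'$ be $\delta$-charts, with $\delta$ small in terms of $n$ and $\eta$. One of the following holds.
\begin{enumerate}
\item[(a)] The measure $u'_*\nu_u$ gives mass at least $1-\eta$ to a ball of radius $\eta$. In this case $\langle\theta_u,\theta_{u'}\rangle\le C\sqrt\eta$ in $L^2(M,g)$.
\item[(b)] There is a M\"obius transformation $\gamma$ with $|\gamma'|\le C_\eta$ and
$$\|\nu_{\gamma u'}-\nu_u\|+\int|\gamma u'-u|\,d\nu_u\le C_\eta\sqrt\delta.$$
\end{enumerate}
\end{lem}

\begin{pf}
Suppose that a ball of small radius $r$ has $u'_*\nu_u$-mass at least $\frac13$. Let $\chi$ be the logarithmic cut-off equal to $1$ on this ball and to $0$ outside the concentric ball of radius $\sqrt r$. Then $f=\chi\circ u'$ satisfies $\|df\|_n^n\le C|\log r|^{1-n}+C_r\delta$. By Lemma \ref{poin}(a), $f$ is close in $L^1(\nu_u)$ to a constant, which must be close to $1$. For a suitable $r=r(n,\eta)$ this gives the first assertion of (a). The second follows from the Cauchy--Schwarz inequality on the preimages of the ball and of its complement.

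Suppose now that there is no such ball. For $a$ in the open unit ball, let $\gamma^a$ be the hyperbolic translation taking $0$ to $a$. When $|a|$ is close enough to $1$, in terms of $r$, the centre of mass of $(\gamma^au')_*\nu_u$ has positive scalar product with $a$. As in \cite{Her}, Brouwer's theorem gives $\gamma$ with $|\gamma'|\le C_r$ and $\int\gamma u'\,d\nu_u=0$. Lemma \ref{comp} applied to $\gamma u'$ gives (b).
\end{pf}

From now on $L<1+\eps$, and a $C_1\eps$-chart is called \emph{good}. We write $o(1)$ for quantities that tend to $0$ with $\eps$ at a rate depending only on $n$ and on the fixed parameters $R,k,\eta$, and never on $(M,g)$. A \emph{convex domain} is a compact connected submanifold of codimension $0$ with smooth strictly convex boundary.

\begin{lem}\label{fill}
If $\eps$ is small in terms of $n$, there is a complete connected Riemannian manifold $W$ of dimension $n+1$ containing a convex domain whose boundary is diffeomorphic to $M$. Its sectional curvature is $-1+o(1)$ and the inverse of its injectivity radius is $o(1)$. To each $x\in W$ is attached a good chart $u_x$ such that, with $\nu_x=\nu_{u_x}$ and $\theta_x=\theta_{u_x}$:
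\begin{enumerate}
\item[(a)] if $d(x,y)\le R$, then $\nu_y\le C_R\nu_x$ up to a measure of mass $o(1)$;
\item[(b)] if $\eps$ is small in terms of $\eta$ and $\langle\theta_x,\theta_y\rangle\ge\eta$, then $d(x,y)\le C_\eta$.
\end{enumerate}
\end{lem}

\begin{pf}
Let $\mathbb H$ be the hyperbolic space bounded by $\Sp^n$, and $B_R$ its ball of radius $R$ about the origin. Let $\gamma_z$ be a M\"obius transformation taking $z\in\mathbb H$ to the origin. The map $\Theta(z)=|\gamma_z'|^{n/2}\in L^2(\sigma)$ is an immersion, equivariant for a unitary representation of the M\"obius group. The product $\langle\Theta(z),\Theta(z')\rangle$ depends only on $d(z,z')$, is less than $1$ for $z\ne z'$, and tends to $0$ at infinity. So $\Theta$ is a homothetic embedding. The nearest point projection on its image is smooth, with bounded derivatives, on a tube of small radius $10\tau$, where $\tau=\tau(n)$.

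Let $\mathcal H=L^2(M,g)$ and $X=\{\theta_u:u\hbox{ good}\}\subset\mathcal H$. For a chart $u$ put
$$\Theta_u(z)=\theta_{\gamma_zu}=(\Theta(z)\circ u)\,\theta_u.$$
Since $u_*\nu_u=\sigma$, the image $\Sigma_u$ of $\Theta_u$ is congruent to that of $\Theta$. Also $\Sigma_{\gamma u}=\Sigma_u$. Let $u,u'$ be good and $z\in B_R$. Lemmas \ref{impr} and \ref{dich} give respectively:
\begin{enumerate}
\item[(A)] $\Theta_u(z)$ is at distance $o(1)$ from $X$;
\item[(B)] if $\langle\Theta_u(z),\theta_{u'}\rangle\ge\eta$, then $\Theta_{\gamma u'}-\Theta_{\gamma_zu}=o(1)$ in $C^k(B_R)$ for some $\gamma$ with $|\gamma'|\le C_\eta$.
\end{enumerate}

We glue the $\Sigma_u$ together. Let $\pi_u(h)$ be the point of $\Sigma_u$ nearest to $h$, and $q_u(h)$ the orthogonal projection on the tangent space at that point. Choose a maximal $\tau$-separated family $(\theta_{u_i})$ in $X$. By (B), the balls $B(\theta_{u_i},4\tau)$ have bounded overlap. So on the $2\tau$-neighbourhood of $X$ there is a subordinate partition of unity $(\chi_i)$ with bounded derivatives. Let $\pi=\sum\chi_i\pi_{u_i}$, and let $q$ be the spectral projection of $\sum\chi_iq_{u_i}$ for the eigenvalues near $1$. By (A) and (B), $\pi-\pi_u$ and $q-q_u$ are $o(1)$ in $C^k$ on the $\frac32\tau$-neighbourhood of $\Theta_u(B_R)$, for every good $u$. Define
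$$W=\big\{h\in\mathcal H:\ \mathrm{dist}(h,X)<\tau,\ (1-q(h))(h-\pi(h))=0\big\}.$$
Write $h=\Theta_u(z)+\xi$, with $z\in B_R$, $\xi$ normal to $\Sigma_u$ and $\|\xi\|<\frac32\tau$. The operator $1-q_u$ is injective on the range of $1-q$. Applying it, the equation becomes $\xi+o(1)=0$ in the normal space, with an error that is small in $C^k$. There is a unique solution $\xi(z)$, and it is $o(1)$ in $C^k$. By (A), the part of $W$ in this tube is therefore the image of an embedding
$$\iota_u:B_R\to W,\qquad\iota_u-\Theta_u=o(1)\hbox{ in }C^k.$$
Every $x\in W$ lies in $\iota_u(B_1)$ for some good $u$. So by (A) we can choose a good $u_x$ with $\|x-\theta_x\|=o(1)$.

We give $W$ the induced metric, scaled by the constant that makes $\Theta$ isometric. Each $\iota_u$ is injective and pulls it back to a metric that is $o(1)$-close in $C^2(B_R)$ to the hyperbolic one. This gives completeness and the statements on curvature and injectivity radius. If $d(x,y)\le R$, then $\theta_y=\Theta_{u_x}(z)+o(1)$ with $z\in B_{R+1}$, which gives (a). Property (b) follows from (B).

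We now find $M$ at infinity in $W$. Let $\zeta$ be a nonincreasing cut-off, equal to $1$ near $0$ and supported below the injectivity radius of $g$. Identify $\Sp^n$ with $\R^n\cup\{\infty\}$, and $\mathbb H$ with the upper half-space. For $p\in M$ and $r>0$, let $u_{p,r}(\exp_p\xi)=\xi/(r\zeta(|\xi|))$, extended by $\infty$. These maps are smooth of odd degree, and $E(u_{p,r})\to1$ uniformly as $r\to0$. Put also
$$\vartheta(p,r)=\omega_n^{-\frac12}\,\zeta(d(p,\cdot))\Big(\frac{2r}{r^2+d(p,\cdot)^2}\Big)^{\frac n2}\in\mathcal H.$$
As $r\to0$, the difference $\vartheta(\exp_p(ry),rs)-\Theta_{u_{p,r}}(y,s)$ tends to $0$ in $C^k_{loc}$ in the variables $(y,s)\in\mathbb H$, uniformly in $p$. Indeed, on $B_{Kr}(p)$ both terms converge after rescaling to the Euclidean kernel. Outside this ball they are, with their derivatives, $O(K^{-n/2})$ in $L^2$.

Fix $r_1$ small in terms of $(M,g)$ and $\eps$. For $r<2r_1$ the chart $u_{p,r}$ is good; let $j(p,r)$ be the point of $W$ nearest to $\vartheta(p,r)$. In the coordinates $(y,s)$, the map $j$ is $o(1)$-close in $C^k$ to $\iota_{u_{p,r}}$. So it is a local diffeomorphism, and it induces a metric close to $(g+dr^2)/r^2$. If $j(p,r)=j(p',r')$, then $\langle\vartheta(p,r),\vartheta(p',r')\rangle\ge\frac12$. This bounds $|\log(r/r')|$ and $d(p,p')/r$, so both points lie in one coordinate patch and coincide. Thus $j$ embeds $M\times(0,r_1]$ as a closed end of $W$. We keep only the component of $W$ that contains it, and set $\Omega=W\setminus j(M\times(0,r_1))$. Then $\Omega$ is connected and $\partial\Omega\cong M$. The boundary is strictly convex, because $\Omega$ is locally close to a horoball there.

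It remains to see that $\Omega$ is compact. Fix a small $\eta_0=\eta_0(n)$. Suppose that some ball of radius at most $r_1$ has $\nu_x$-mass at least $\eta_0$, and take such a ball $B_r(p)$ with $r$ minimal. Apply Lemma \ref{dich} to $u_x$ and $u_{p,r}$, with $\eta\ll\eta_0$. In case (a), the ball of radius $\eta$ would meet the hemisphere $u_{p,r}(B_r(p))$. Its preimage would then lie in a ball of radius less than $r$, against minimality. So case (b) holds, and $x$ is at bounded distance from $j(p,r)$.

If $\Omega$ were not compact, we could therefore find good charts $u_k$ with energy at most $2\eta_0$ on each ball of radius $r_1$ and, by (b), with $\langle\theta_{u_k},\theta_{u_l}\rangle<\frac12$ for $k\ne l$. We may assume that $u_k\rightharpoonup u$ in $W^{1,n}$. By (\ref{moll}), $u_k$ is homotopic to $u_k^s/|u_k^s|$ for $s\le r_1$. These maps converge uniformly to $u^s/|u^s|$, which thus has odd degree and energy at least $1$. Letting $s\to0$ gives $E(u)\ge1$. By (\ref{conv}), $\limsup\|d(u_k-u)\|_n^n\le C\eps$. Hence $\|\nu_{u_k}-\nu_{u_l}\|=o(1)$ for large $k$ and $l$, a contradiction.
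\end{pf}

We turn to the topology of convex domains. The next lemma is purely geometric.

\begin{lem}\label{geo}
Given $\lambda\ge2$ and an integer $N\ge1$, there are $\rho=\rho(n,\lambda)$ and $R=R(n,\lambda,N)$ with the following property. Let $W^{n+1}$ be complete and connected, with curvature in $[-2,-\frac12]$ and injectivity radius at least $R$. Let $\Omega\subset W$ be a convex domain. Then either $\partial\Omega\in\mathcal S_n$, or $W$ contains a nonempty finite $1$-separated set $V$ such that
\begin{equation}\label{expand}\#\{y\in V:d(y,S)\le\rho\}\ge\lambda\,\#S\quad\hbox{for all }S\subset V\hbox{ with }\#S\le N.\end{equation}
\end{lem}

\begin{pf}
For a geodesic line $\ell$ in the universal cover $\widetilde W$, let $\ell(t(y))$ be the projection of $y\in\widetilde W\cup\partial\widetilde W$ on $\ell$. The function $t$ is $1$-Lipschitz. Since triangles are thin, there is a constant $C_0$ such that the geodesic $[y,y']$ lies in the $C_0$-neighbourhood of the broken geodesic with vertices $y,\ell(t(y)),\ell(t(y')),y'$. If $|t(y)-t(y')|\ge C_0$, the broken geodesic also lies in the $C_0$-neighbourhood of $[y,y']$.

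Assume that there is no such set $V$. We show that every convex domain $\Omega$ in a covering of $W$ is obtained from balls by attaching $1$-handles, which implies $\partial\Omega\in\mathcal S_n$. We argue by induction on the rank of $\Gamma=\pi_1(\Omega)$. The universal cover $\widetilde\Omega$ embeds as a convex subset of $\widetilde W$, so $\Gamma\subset\pi_1(W)$. If $\Gamma$ is trivial, $\Omega$ is a ball.

Otherwise the limit set $\partial\Gamma$ has at least two points. Call \emph{$\Gamma$-line} a line with both ends in $\partial\Gamma$. By a theorem of Bowditch \cite[\S2.5]{Bow}, the convex hull of $\partial\Gamma$ lies within a distance $C$ of the union of the $\Gamma$-lines. Smoothing the distance function \cite{GW,PP} gives a convex domain of $\widetilde W/\Gamma$ lying between the $1$- and $2$-neighbourhoods of the convex core. It is diffeomorphic to $\Omega$, because a large neighbourhood of $\Omega$ is obtained from either domain by adding a collar along normal geodesics. We replace $\Omega$ with this domain, and set $C_2=C_0+C+2$ and $D=20C_2$.

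We claim that for some parametrized $\Gamma$-line, no $\xi\in\partial\Gamma$ has $|t(\xi)|\le D$. Suppose not. Let $V$ be a maximal $1$-separated subset of the projection to $W$ of the union of the $\Gamma$-lines. It is finite and nonempty, and we shall check (\ref{expand}).

Splitting $S$ into classes at mutual distance greater than $2\rho$, we may assume that $S\subset B(o,2N\rho)$ for some point $o$. For $R$ large we identify $B(o,(2N+1)\rho)$ with a ball of $\widetilde W$. Let $x\in S$. After conjugating $\Gamma$, we have $x=\ell(0)$ for a $\Gamma$-line $\ell$, which we orient so that $t(o)\le0$. Let $D'=2D+3C_0+3$. For $1\le i\le k$ choose $\xi_i\in\partial\Gamma$ with $|t(\xi_i)-iD'|\le D$. If $\rho$ is large in terms of $k$, the ray from $\ell(t(\xi_i))$ to $\xi_i$ contains a point at distance $\rho-C_0-1$ from $x$. This point is within $C_0$ of the $\Gamma$-line from $\ell(-\infty)$ to $\xi_i$, hence within $C_0+1$ of some $y_i\in V$. The points $y_i$ are distinct, since the values $t(y_i)$ are. They satisfy $\rho-2C_0-2\le d(x,y_i)\le\rho$, and $[o,y_i]$ passes within $C_0$ of $x$. So $y_i$ determines $x$ up to a distance $C$, and each point of $V$ arises from at most $C$ points of $S$. Taking $k\ge C\lambda$ gives (\ref{expand}). This contradiction proves the claim.

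Let $\ell$ be the line given by the claim. Apply the property of thin triangles to the ends of the other $\Gamma$-lines. It shows that their points with $|t|\le D-C_0$ are within $C_0$ of $\ell$. Hence the points of $\widetilde\Omega$ with $|t|\le19C_2$ are within $C_2$ of $\ell$. For $R$ large, this part of $\widetilde\Omega$ embeds in $\Omega$. Let $T=10C_2$. Each slice $\widetilde\Omega\cap\{t=s\}$ with $|s|\le T$ is star-shaped about $\ell(s)$, with boundary transverse to the rays. So $H=\widetilde\Omega\cap\{|t|\le T\}$ is a $1$-handle in $\Omega$.

Remove $H$ from $\Omega$ and put back the two disjoint caps $H\cap\overline B(\ell(\pm T),3C_2)$. The result is locally either $\Omega$ or the intersection of $\Omega$ with a ball. We round its corners by a regularized maximum of convex defining functions, and obtain a union $\Omega'$ of one or two convex domains. Each cap is a half-ball, star-shaped about $\ell(\pm T)$ and attached along its flat face. Hence $\Omega$ is diffeomorphic to $\Omega'$ with a $1$-handle attached.

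If $\Omega'$ is connected, then $\Gamma=\pi_1(\Omega')*\mathbb Z$. Otherwise $\Gamma$ is the free product of the groups of the two components. Neither is trivial: a simply connected component would lift to a compact part of $\widetilde\Omega$ cut off by $H$, whereas $\ell$ leaves $H$ through both ends and never returns. By Grushko's theorem the ranks decrease in both cases, and the induction is complete.
\end{pf}

To exclude the set $V$, we need to cut an arbitrary measure on $M$ at bounded cost.

\begin{lem}\label{cut}
There are $p$ and $K$, depending only on $n$, with the following property. If $L\le2$ and $\beta$ is a measure on $M$ with bounded density, there are Lipschitz functions $f_1,\dots,f_p:M\to[0,1]$ with
$$\max_if_i\equiv1,\qquad\|df_i\|_n\le K/2,\qquad\beta(\{f_i>0\})\le\tfrac12\,4^{-n}\beta(M).$$
\end{lem}

\begin{pf}
Assume that $\beta(M)=1$ and take $\Psi$ from Lemma \ref{bal} with $\eta=\frac12$. Let $f=\langle\xi,\Psi-\int\Psi\,d\beta\rangle$, where $\xi$ is a standard Gaussian vector. The expectation of $\int f^2d\beta$ is at least $\frac34$. Those of $\int f^4d\beta$ and $\|df\|_n^n$ are at most $C$. By the Paley--Zygmund and Markov inequalities, some $\xi$ gives $\int f^2d\beta\ge\frac12$ and $\int f^4d\beta+\|df\|_n\le C$. As $\int f\,d\beta=0$, H\"older's inequality shows that both sets $\{\pm f\ge c\}$ have mass at least $c$.

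The functions $f_\pm=\min(1,\max(0,1\pm f/c))$ then satisfy $\max(f_+,f_-)\equiv1$, $\|df_\pm\|_n\le C$ and $\beta(\{f_\pm>0\})\le1-c$. We repeat the construction with $\beta$ restricted to each set $\{f_\pm>0\}$, and take minima. A number of steps depending only on $n$ suffices.
\end{pf}

We can now prove (i). Let $W$ be given by Lemma \ref{fill}. Put $\lambda=2p$, and let $\rho$ be given by Lemma \ref{geo}. Fix $\eta$ with $(p+3C_\rho)\eta\le\frac18$, where $C_\rho$ is the constant of Lemma \ref{fill}(a). For a Lipschitz function $f:M\to[0,1]$ write $\hat f(x)=\int f\,d\nu_x$. We say that $f$ \emph{oscillates} at $x\in W$ if $\int|f-\hat f(x)|\,d\nu_x>\eta$.

We claim that for small $\eps$, a function with $\|df\|_n\le K$ oscillates at no more than $N_0=N_0(n)$ points of any $1$-separated set. Let $x_1,\dots,x_k$ be at mutual distances greater than $C_{\eta'}$, so that $\langle\theta_{x_i},\theta_{x_j}\rangle<\eta'$ by Lemma \ref{fill}(b). The sets $Y_i=\{\theta_{x_i}>\max_{j\ne i}\theta_{x_j}\}$ are disjoint, and $\nu_{x_i}(M\setminus Y_i)\le k\eta'$. For some $i$ we have $\|df\|_{L^n(Y_i)}\le Kk^{-1/n}$. Choose $k$ large, then $\eta'$ and $\eps$ small. By Lemma \ref{poin}(a), $f$ does not oscillate at $x_i$. So the points of oscillation lie in fewer than $k$ balls of radius $C_{\eta'}$, and the claim follows by volume comparison.

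Let $N=(p+1)N_0$, and suppose that $M\notin\mathcal S_n$. For small $\eps$, Lemma \ref{geo} gives a set $V$ satisfying (\ref{expand}), which forces $\#V\ge2N$. Let $\nu=\sum_{x\in V}\nu_x$. Let $\mathcal A$ be the class of Lipschitz functions $\phi:M\to[0,1]$ such that $\|d\phi\|_n\le K$ and $\hat\phi\ge\frac34$ at $2N$ or more points of $V$. It contains the constant $1$, and $\int\phi\,d\nu\ge\frac32N$ on $\mathcal A$.

Given $\phi\in\mathcal A$, apply Lemma \ref{cut} to the measure
$$\beta=K^{-n}|d\phi|^ndv_g+\Big(\int\phi\,d\nu\Big)^{-1}\phi\,\nu,$$
whose mass is at most $2$. The functions $\phi_i=\min(f_i,2\phi)$ satisfy
$$\|d\phi_i\|_n\le\frac K2+2\,\|d\phi\|_{L^n(\{f_i>0\})}\le K,\qquad\int\phi_i\,d\nu\le\frac12\int\phi\,d\nu.$$
By the claim, there is a set $S$ of $N$ points of $V$ at which $\hat\phi\ge\frac34$ and none of $\phi,f_1,\dots,f_p$ oscillates. Let $x\in S$. Since $\max f_i\equiv1$, we have $\hat f_i(x)\ge1-p\eta$ for some $i$. If $d(x,y)\le\rho$, Lemma \ref{fill}(a) gives
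$$\hat\phi_i(y)\ge\min\big(\hat f_i(x),2\hat\phi(x)\big)-3C_\rho\eta-o(1)\ge\tfrac34.$$
By (\ref{expand}) there are at least $2pN$ such points $y\in V$, so one index $i$ serves for $2N$ of them. Then $\phi_i\in\mathcal A$. We can thus halve $\int\phi\,d\nu$ indefinitely within $\mathcal A$, which is absurd. All the conditions imposed on $\eps$ depend only on $n$. Hence $L\ge1+\eps(n)$ whenever $M\notin\mathcal S_n$, and (i) is proved.

\medskip For (ii) we stretch necks, as was done for surfaces in \cite{Gir,P14,KM}. Let $M$ be a connected sum of $k\ge1$ bundles. The sphere minus $2k$ points has a conformal metric whose ends are half-cylinders $[0,\infty)\times\Sp^{n-1}$. Truncate them at length $T^2$, where $T$ is a large integer, and glue them in pairs by suitable isometries. This gives a metric $g_T$ on $M$ containing $k$ cylinders of length $2T^2$.

Let $\tilde g\in[g_T]$ have volume $1$. Each of these cylinders contains a subcylinder $Z_j$ of length $T$ whose $\tilde g$-volume is at most $1/T$. The complement of the middle spheres of the $Z_j$ has a conformal embedding $\iota$ into $\Sp^n$. By Hersch's argument we may assume that $\int\iota\,dv_{\tilde g}=0$. Let $\chi$ vanish on the middle spheres, equal $1$ outside the $Z_j$, and be affine in between. Then $\|d\chi\|_n^n\le CkT^{1-n}$. The map $\chi\iota$ is Lipschitz on $M$ and has variance at least $1-Ck/T$. By H\"older's inequality,
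$$\Big(1-\frac{Ck}T\Big)\lambda_1(\tilde g)\le\|d(\chi\iota)\|_n^2\le\Big(\sqrt n\,\omega_n^{\frac1n}+(CkT^{1-n})^{\frac1n}\Big)^2.$$
This bound does not depend on $\tilde g$. Letting $T\to\infty$ and using (\ref{low}), we get $I_1(M)=n\omega_n^{2/n}$. This proves (ii), and Theorem \ref{main} follows.

\end{document}
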